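\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Open question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pfin}{p_{\mathrm{fin}}}

\begin{document}

\title{On the percolation of finite clusters in the divide and color model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the divide and color model, each cluster of Bernoulli bond percolation with parameter $p$ is painted black with probability $r$ and white otherwise. On $\Z^2$, once $p$ reaches $p_c$, the finite black bond clusters do not percolate for any $r<1$.

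We prove that the opposite holds on $\Z^d$ for every $d\geq4$: if $r$ is close to $1$, they percolate for all $p$ up to some $p_0>p_c$. In particular, the critical value function is bounded away from $1$, and the complement of the infinite bond cluster percolates for some $p>p_c$. The last statement answers a question of Grimmett, Holroyd and Kozma in every dimension except three. The main tool is an inequality valid on all graphs of bounded degree: the number of places where three distinct clusters meet has an exponential tail.
\end{abstract}

\section*{Introduction}

H\"aggstr\"om's divide and color (DaC) model \cite{Haggstrom} builds a dependent coloring of the vertices of a graph $G$ from two layers of randomness, governed by parameters $p,r\in[0,1]$.

\begin{itemize}
\item Dividing. The edges are independently open with probability $p$ and closed otherwise. The connected components of the open subgraph are the \emph{bond clusters}.
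\item Coloring. The bond clusters, finite or not, are independently painted black with probability $r$ and white otherwise.
\end{itemize}

We write $\mu_{p,r}$ for the law of the colors, and $E^b_\infty$ for the event that $G$ contains an infinite path of black vertices. Such a path may use closed edges. The \emph{critical value function} is
\[
r_c^G(p)=\inf\{r:\mu_{p,r}(E^b_\infty)>0\}.
\]
Above the bond percolation threshold $p_c=p_c^G$ it vanishes, simply because an infinite bond cluster can be black.

Below $p_c$, this function was investigated by B\'alint, Camia and Meester \cite{BCM} and by B\'alint, Beffara and Tassion \cite{BBT}, who proved that $r_c^{\Z^2}$ is continuous on $[0,1/2)$. Here we ask what happens when $p$ reaches and passes $p_c$. On the square lattice, the answer is dictated by the open circuits that surround the origin. At $p=1/2$, each of them is white with probability $1-r$, and $r_c^{\Z^2}(1/2)=1$. For $p>1/2$ they belong to the infinite bond cluster, so that $\mu_{p,r}(E^b_\infty)=r$ (see \cite{BCM,BBT}).

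In higher dimension a circuit is no obstacle. To confine the black vertices, large bond clusters would have to assemble into closed hypersurfaces, and the question is whether they do so near criticality. For $r=1$, with the infinite bond cluster painted white, this question was posed by Grimmett, Holroyd and Kozma \cite{GHK}. Let $X$ be the subgraph induced by the vertices whose bond cluster is finite, and let $\pfin$ be the supremum of those $p$ for which $X$ has an infinite component with positive probability. Clearly $\pfin\geq p_c$, with equality on $\Z^2$. They asked whether $\pfin>p_c$ on $\Z^d$ for all $d\geq3$.

\subsection*{Statement of the results}

By a \emph{$d$-dimensional lattice} we mean a translation-invariant graph of finite degree with vertex set $\Z^d$ which contains all nearest-neighbor edges. The main example is the usual graph $\Z^d$, but spread-out lattices of any range are allowed. Let $B_n(x)$ be the ball of radius $n$ around $x$ for the supremum norm.

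\begin{Theorem}\label{main}
Let $G$ be a $d$-dimensional lattice with $d\geq4$, and let $\rho\geq0$ be an integer. There exist $p_0>p_c^G$ and $r_0<1$ such that the following holds for all $p\leq p_0$ and $r\geq r_0$. Almost surely, there is an infinite nearest-neighbor path $(x_n)$ such that every vertex of $\bigcup_nB_\rho(x_n)$ is black and belongs to a finite bond cluster.
\end{Theorem}

For the DaC model, this reverses both planar facts recalled above.

\begin{Corollary}\label{cordac}
On every lattice $G$ of dimension $d\geq4$, we have $\sup_{p}r_c^G(p)<1$, and in particular $r_c^G(p_c^G)<1$. Moreover, $\mu_{p,r}(E^b_\infty)=1$ for some $p>p_c^G$ and $r<1$.
\end{Corollary}

Taking $r=1$, we obtain the following.

\begin{Corollary}\label{corfin}
On every lattice of dimension $d\geq4$, we have $\pfin>p_c$. More strongly, for every $\rho$ there is $p>p_c$ at which the vertices at distance greater than $\rho$ from the infinite bond cluster percolate.
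\end{Corollary}

The inequality $\pfin>p_c$ was proved in \cite{GHK} for $\Z^d$ with $d\geq19$, and for sufficiently spread-out lattices with $d\geq7$, using the mean-field behavior of critical percolation. The work of Fitzner and van der Hofstad \cite{FH} lowers $19$ to $11$. Bock, Damron, Newman and Sidoravicius \cite{BDNS} reached $d\geq10$ by constructing paths of isolated vertices. Recently, Jiang and Lang \cite{JL} studied such coexistence questions for percolation and for the Ising model, where they go back to \cite{ABL}; their results also concern high dimensions ($d\geq8$ for the Ising model). As far as we know, the inequality had not been proved in any dimension $d\leq6$. Our proof needs no estimate on critical exponents or on the value of $p_c$. It does not cover $d=3$, which remains open.

The approach is to lower $p$ slightly below $p_c$, so that the infinite cluster breaks into finite pieces. If these pieces tile a hypersurface, then three of them must meet along a set of dimension $d-3$. For $d\geq4$, this set contains long paths. We exclude such paths by means of the next theorem. For a set $T$ of vertices, let $C(T)$ be the union of the bond clusters that meet $T$.

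\begin{Theorem}\label{three}
For all $\Delta,m\geq1$ and $\delta\in(0,1/2]$ there is $c>0$ with the following property. Consider bond percolation with parameter $p\in[\delta,1-\delta]$ on a countable graph with degrees at most $\Delta$. Let $\mathcal Q$ be a family of pairwise disjoint connected sets, each with at most $m$ vertices, and let $T_1,T_2,T_3$ be disjoint sets of vertices. Let $\mathcal S$ be the event that $C(T_1),C(T_2),C(T_3)$ are pairwise disjoint, and let $N$ be the number of sets in $\mathcal Q$ that meet all three of them. Then
\[
\Prob(\mathcal S\cap\{N\geq n\})\leq2e^{-cn}\qquad\text{for all }n\geq0.
\]
\end{Theorem}

The constant $c$ depends neither on the sets $T_i$ nor on the distance from $p$ to $p_c$. No such bound holds for two clusters, since the expected number of closed pivotal edges for a critical crossing of a large square is unbounded. Contacts between two clusters are the subject of the estimates of Aizenman, Kesten and Newman \cite{AKN}. For three clusters, a bound on the first moment of $N\one_{\mathcal S}$ follows from the trifurcation idea of Burton and Keane \cite{BK}, and Theorem~\ref{three} may be seen as an exponential version of it.

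Section~\ref{defs} contains the notation and the results that we quote. Theorem~\ref{three} is proved in Section~\ref{contacts}, by counting certain cuts in a deterministic graph. In Section~\ref{paths} we deduce that long paths of triple points are unlikely, and in Section~\ref{perco} we combine this with the Hex theorem to prove Theorem~\ref{main}.

\section{Definitions and notation}\label{defs}

Except in Section~\ref{contacts}, $G$ is a fixed $d$-dimensional lattice with $d\geq2$ and degree $\Delta$, so that $0<p_c<1$. We write $\|\cdot\|$ for the supremum norm. A \emph{$*$-path} is a sequence of points of $\Z^d$ in which consecutive points are at distance at most $1$ for this norm.

A bond configuration is denoted by $\eta$, its law by $\nu_p$, and the vertex set of the bond cluster of $x$ by $C_x$. As in \cite{BBT}, we generate the colors by enumerating the vertices and taking independent Bernoulli($r$) variables $\kappa(x)$: the cluster $C$ is black when $\kappa(\min C)=1$.

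We use four known results. The first is the exponential decay in the subcritical phase.

\begin{Theorem}[\cite{Menshikov,AB}; see also \cite{DT}]\label{decay}
For every $p<p_c$ there is $\psi(p)>0$ such that $\nu_p(C_0\not\subset B_n(0))\leq e^{-\psi(p)n}$ for all $n\geq1$.
\end{Theorem}

The second comes from a recent preprint, where it is proved for all infinite, connected, locally finite quasi-transitive graphs with $p_c<1$. It enters only once, in the last step of the proof of Theorem~\ref{main}, and it is not needed for $p<p_c$.

\begin{Theorem}[\cite{OpenAI}]\label{critical}
At $p=p_c$, all bond clusters are almost surely finite.
\end{Theorem}

The third takes care of small values of $p$.

\begin{Theorem}[\cite{BBT}]\label{dom}
The measure $\mu_{p,r}$ stochastically dominates Bernoulli site percolation with parameter $r(1-p)^\Delta$.
\end{Theorem}

The last is the Hex theorem for four players.

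\begin{Theorem}[\cite{Gale}]\label{hex}
If $\{-n,\dots,n\}^4$ is covered by sets $W_1,\dots,W_4$, then for some $i$ there is a $*$-path in $W_i$ from the face $\{z_i=-n\}$ to the face $\{z_i=n\}$.
\end{Theorem}

\section{Contacts between three clusters}\label{contacts}

This section is devoted to Theorem~\ref{three}. We call the members of $\mathcal Q$ \emph{blocks}. The plan is to choose $j$ blocks that meet all three clusters, and to join the clusters inside each of them. This changes the probability of the configuration by a factor at most exponential in $j$. The point is that the chosen blocks can be recovered from the new configuration, up to exponentially many possibilities.

Let $H$ be a finite graph with degrees at most $\Delta$, and let $T_1,T_2,T_3$ be disjoint sets of vertices of $H$. Let $\mathcal Q$ be a family of pairwise disjoint sets of size at most $m$. We call $J\subset\mathcal Q$ a \emph{three-way cut} of $H$ if there are a partition $(A_1,A_2,A_3)$ of the vertex set of $H$ and, for each $Q\in J$, a connected subgraph $P_Q$ of $H$ with vertices in $Q$, such that:
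\begin{enumerate}
\item[(a)] for each $i$, we have $T_i\subset A_i$, and every vertex of $A_i$ is joined to $T_i$ by a path of $H$ inside $A_i$;
\item[(b)] every $P_Q$ meets each of $A_1,A_2,A_3$;
\item[(c)] every \emph{crossing edge}, that is, every edge of $H$ between two different parts, belongs to some $P_Q$, and each $P_Q$ contains at most two crossing edges.
\end{enumerate}

\begin{Lemma}\label{count}
There is $K_1=K_1(\Delta,m)$ such that, for every $j\geq0$, the graph $H$ has at most $K_1^j$ three-way cuts with $j$ blocks.
\end{Lemma}

We first explain why this lemma gives the theorem.

\paragraph{Proof of Theorem~\ref{three}.}
Set $K=K_1(2/\delta)^{\Delta m}$. We will show that
\begin{equation}\label{moments}
\E\left[\binom Nj\one_{\mathcal S}\right]\leq K^j\qquad\text{for all }j\geq0.
\end{equation}
Multiplying by $(2K)^{-j}$ and summing over $j$ gives $\E[(1+\frac1{2K})^N\one_{\mathcal S}]\leq2$, and the theorem follows by Markov's inequality. It is enough to prove \eqref{moments} on finite graphs. Indeed, along an exhaustion by finite induced subgraphs, the corresponding numbers of blocks increase to $N$, and the corresponding separation events contain $\mathcal S$.

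The left side of \eqref{moments} is the sum of $\nu_p(\eta)$ over all pairs $(\eta,J)$, where $\eta\in\mathcal S$ and $J$ is a set of $j$ blocks that meet each of the sets $D_i=C(T_i)$. Fix such a pair, and call a vertex \emph{free} if it lies outside $D_1\cup D_2\cup D_3$.

For $Q\in J$, let $P_Q$ be a tree inside $Q$ that meets $D_1$, $D_2$ and $D_3$, and is minimal for inclusion. It has at least two leaves. By minimality, each leaf is the only vertex of $P_Q$ in one of the sets $D_i$. Remove two leaves, belonging to $D_{i'}$ and $D_{i''}$, say. What remains is connected, avoids $D_{i'}\cup D_{i''}$, and meets the third set $D_i$. We assign the free vertices of $P_Q$ to this third index $i$. Let $A_i$ consist of $D_i$ and of all the free vertices assigned to $i$.

Define $\eta'$ from $\eta$ by opening all edges of the trees $P_Q$, and closing all other edges incident to a free vertex of one of these trees. No open edge inside a set $D_i$ gets closed. An $\eta'$-open edge with an endpoint in $A_1\cup A_2\cup A_3$ either belongs to a tree $P_Q$ or has both endpoints in the same $D_i$.

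Let $H(\eta')$ be the graph formed by the bond clusters of $\eta'$ that meet $T_1\cup T_2\cup T_3$, with their open edges. By the last paragraph, its vertex set is $A_1\cup A_2\cup A_3$, and its crossing edges are the edges at the two chosen leaves of each tree. Conditions (a)--(c) hold, so $J$ is a three-way cut of $H(\eta')$.

The configurations $\eta$ and $\eta'$ differ only on edges that touch a block of $J$, and there are at most $\Delta mj$ of those. Hence $\nu_p(\eta)\leq\delta^{-\Delta mj}\nu_p(\eta')$. Given $\eta'$, there are at most $K_1^j$ possibilities for $J$ by Lemma~\ref{count}, and then at most $2^{\Delta mj}$ for $\eta$. Summing over $\eta'$ proves \eqref{moments}. \qed

\bigskip

To prove the lemma, we locate some blocks of a hidden three-way cut by asking a small number of questions. The device of querying vertices just beyond the farthest minimum cut is borrowed from the theory of important separators, due to Marx \cite{Marx} and Chen, Liu and Lu \cite{CLL}. We add to it the observation that, because of (b), rotating between the three parts makes the minimum cuts grow geometrically until they run into the hidden blocks.

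\paragraph{Proof of Lemma~\ref{count}.}
For a set $U$ of vertices, let $\partial U$ be the set of edges of $H$ with exactly one endpoint in $U$. Recall the submodularity inequality
\begin{equation}\label{submod}
|\partial(U\cap U')|+|\partial(U\cup U')|\leq|\partial U|+|\partial U'|.
\end{equation}
Order the vertices of $H$. Fix a three-way cut $J$ with $j\geq1$ blocks, together with a partition $(A_i)$ and subgraphs $(P_Q)$ satisfying (a)--(c).

A \emph{question} consists in choosing a vertex and learning which part contains it. Let $Y_i\subset A_i$ consist of $T_i$ and of the vertices found so far to lie in $A_i$. Call a set $U$ \emph{$i$-feasible} if it contains $Y_i$ and is disjoint from the other two sets $Y_{i'}$. Put
\[
\lambda_i=\min\{|\partial U|:U\text{ is $i$-feasible}\},\qquad\Lambda=\lambda_1+\lambda_2+\lambda_3.
\]
These numbers cannot decrease when a question is asked. Since $A_i$ is $i$-feasible, (c) gives $\lambda_i\leq2j$. By (a) and (b), the graph $H$ contains a path from $T_i$ to each of the other two sets, so $\lambda_i\geq1$. By \eqref{submod}, the union of two minimizers is a minimizer, so there is a largest one, which we denote by $U_i$.

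\medskip\noindent\emph{Step 1: one round of questions.}
At the start of a round, let $t$ be the first index for which $\lambda_t$ is smallest. As long as $U_t$ has a neighbor outside $U_t\cup Y_1\cup Y_2\cup Y_3$, ask about the first such neighbor $y$, and update all the quantities above. The round ends when there is no such neighbor. Let $U$ be the final value of $U_t$, and let $a=|\partial U|$ be the final value of $\lambda_t$. We claim that the round has at most $2a$ questions.

If $y\notin A_t$, then $U_t$ remains $t$-feasible, so neither $U_t$ nor $\lambda_t$ changes. If $y\in A_t$, then $\lambda_t$ increases strictly, because no former minimizer contains $y$. In that case, let $U_t$ and $U_t'$ be the old and the new largest minimizers. The set $U_t\cap U_t'$ was feasible before the question, so $|\partial(U_t\cap U'_t)|\geq|\partial U_t|$. By \eqref{submod}, $|\partial(U_t\cup U_t')|\leq|\partial U_t'|$. As $U_t\cup U'_t$ is feasible after the question, it follows that $U_t\subset U_t'$.

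Thus at most $a$ questions have the answer $t$, and $U_t$ only grows during the round. A vertex that receives another answer is therefore still adjacent to $U$, and outside $U$, at the end. There are at most $a$ such vertices, which proves the claim.

\medskip\noindent\emph{Step 2: the outcome of a round.}
Let $u$ and $w$ be the two indices other than $t$. At the end of the round, every vertex outside $U$ that is adjacent to $U$ lies in $A_u\cup A_w$. By (a), this implies
\begin{equation}\label{contained}
A_t\subset U.
\end{equation}
Let $J_0$ be the set of $Q\in J$ such that $P_Q$ has a vertex outside $U$, and let $b=|J_0|$. By (b) and \eqref{contained}, every $P_Q$ meets $U$. Hence $P_Q$ contains an edge of $\partial U$ for every $Q\in J_0$.

The sets $A_u\setminus U$ and $A_w\setminus U$ are $u$-feasible and $w$-feasible, respectively. An edge in the boundary of one of them either belongs to $\partial U$ or, by \eqref{contained}, joins these two sets. An edge of the first kind is in only one of the two boundaries. An edge of the second kind is a crossing edge of some $P_Q$ with $Q\in J_0$, so there are at most $2b$ of them. Consequently, at the end of the round,
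\begin{equation}\label{growth}
\lambda_u+\lambda_w\leq a+4b.
\end{equation}

\medskip\noindent\emph{Step 3: stopping.}
If $b\geq a/20$, we stop. Otherwise we begin a new round, keeping the sets $Y_i$. In the latter case, \eqref{growth} gives $\lambda_u+\lambda_w\leq6a/5$. Since $\lambda_t$ was the smallest of the three numbers when the round began, it was then at most $3a/5$. So $\Lambda$ has increased by at least $2a/5$ during the round. As $a\geq1$ and $\Lambda\leq6j$, we stop after finitely many rounds.

From now on, $U$, $a$, $J_0$ and $b$ refer to the last round. We have $1\leq a\leq20b$, and by \eqref{growth} the final value of $\Lambda$ is at most $2a+4b\leq44b$. The final cut sizes of the earlier rounds therefore add up to at most $\frac52\cdot44b=110b$, and those of all rounds to at most $130b$. Altogether, there are at most $130b$ rounds and at most $260b$ questions.

\medskip\noindent\emph{Step 4: counting.}
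Let $f(j)$ be the supremum, over all admissible choices of $H$, $(T_i)$ and $\mathcal Q$, of the number of three-way cuts with $j$ blocks. Then $f(0)=1$. For a given value of $b\in\{1,\dots,j\}$, we describe $J$ by the following data.
\begin{itemize}
\item The number of rounds and the list of answers. There are at most $2^{130b}3^{260b}$ possibilities. They determine $U$, because the choice of each question depends only on $H$, the sets $T_i$ and the previous answers.
\item The set $J_0$. Each of its blocks contains an edge of $\partial U$, so there are at most $2^{20b}$ possibilities.
\item The crossing edges inside the blocks of $J_0$. There are at most $2^{\Delta mb}$ possibilities.
\item The set $J\setminus J_0$. It is a three-way cut, with the same partition, of the graph obtained from $H$ by deleting these crossing edges. There are at most $f(j-b)$ possibilities.
\end{itemize}
With $K_0=2^{150+\Delta m}3^{260}$, we obtain $f(j)\leq\sum_{b=1}^jK_0^bf(j-b)$. By induction, $f(j)\leq(2K_0)^j$. \qed

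\begin{Remark}
Independence of the edges played no role, except to bound the effect of changing one edge. On finite graphs, Theorem~\ref{three} therefore also holds for random-cluster measures with any $q>0$, with a constant depending on $q$.
\end{Remark}

\section{Paths of triple points}\label{paths}

We return to the lattice $G$, with $p<p_c$. In order to pass the critical point later, we add a ghost field, as in \cite{AB}. Each vertex is a \emph{ghost} with probability $h\in[0,1)$, independently of everything else. A bond cluster is \emph{marked} if it is white or contains a ghost. Given $\eta$, the clusters are marked independently, $C$ being marked with probability $1-r(1-h)^{|C|}$. We set
\[
\varepsilon(p,r,h)=\Prob(C_0\text{ is marked})=1-r\,\E\big[(1-h)^{|C_0|}\big].
\]

\begin{Lemma}\label{distinct}
For any vertices $y_1,\dots,y_k$, the probability that they belong to $k$ distinct marked clusters is at most $\varepsilon(p,r,h)^k$.
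\end{Lemma}

\paragraph{Proof.}
Reveal the clusters of $y_1,\dots,y_k$ and their marks one after the other. Suppose that $y_l$ is not in any of the clusters revealed before it. Then $C_{y_l}$ is conditionally distributed as the cluster of $y_l$ in the graph from which those clusters have been removed, so its size is stochastically smaller than $|C_0|$. The marking probability is nondecreasing in the size. Hence $C_{y_l}$ is marked with conditional probability at most $\varepsilon(p,r,h)$. \qed

\bigskip

Fix an integer $R\geq1$. We call $x$ a \emph{triple point} if $B_R(x)$ meets at least three marked clusters. A path of triple points may involve many clusters, in which case Lemma~\ref{distinct} applies. Or it may involve few clusters which meet many times, in which case Theorem~\ref{three} applies. This gives the following estimate, whose constants are uniform as $p\uparrow p_c$.

\begin{Proposition}\label{triple}
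For all $R\geq1$ and $p_1\in(0,p_c)$, there are $\varepsilon_0,c_0,C_0>0$ with the following property. If $p\in[p_1,p_c)$ and $\varepsilon(p,r,h)\leq\varepsilon_0$, then for all $x\in\Z^d$ and $n\geq1$,
\[
\Prob(\text{there is a $*$-path of $n$ distinct triple points starting at $x$})\leq C_0e^{-c_0n}.
\]
\end{Proposition}

\paragraph{Proof.}
Write $\varepsilon=\varepsilon(p,r,h)$ and $M=(2R+1)^d$. Suppose that $x=x_1,\dots,x_n$ is such a path. For each $i$, select three marked clusters that meet $B_R(x_i)$. Let $k\leq3n$ be the total number of distinct clusters selected, and list them in order of first selection. If the $l$th cluster is first selected at index $i_l$, choose one of its vertices $y_l\in B_R(x_{i_l})$. With $y_0=x$, we have
\begin{equation}\label{anchors}
\sum_{l=1}^k\|y_l-y_{l-1}\|\leq n+2Rk\leq(6R+1)n.
\end{equation}

If the $k$ clusters receive independent uniform labels in $\{1,2,3\}$, then three given clusters get three different labels with probability $2/9$. So there is a labeling $\sigma\in\{1,2,3\}^k$ for which this happens to the selected triple at $2n/9$ or more of the indices $i$. Put $T_t=\{y_l:\sigma_l=t\}$ for $t=1,2,3$. The following event $E(\mathbf y,\sigma)$ then occurs:
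\begin{quote}
the vertices $y_1,\dots,y_k$ lie in distinct marked clusters, and there are at least $2n/9$ vertices $v$ such that $B_R(v)$ meets each of $C(T_1),C(T_2),C(T_3)$.
\end{quote}
This event no longer refers to the path, so that we will only have to sum over $\mathbf y$ and $\sigma$.

Now let $\mathbf y$ and $\sigma$ be deterministic. By Lemma~\ref{distinct}, $\Prob(E(\mathbf y,\sigma))\leq\varepsilon^k$. For a second bound, split the balls $B_R(v)$ into $M$ families according to the residue of $v$ modulo $2R+1$. Each family consists of pairwise disjoint connected sets of size $M$. On $E(\mathbf y,\sigma)$, the sets $C(T_t)$ are pairwise disjoint, and in some family at least $2n/(9M)$ balls meet all three of them. Theorem~\ref{three}, with $m=M$ and $\delta=\min(p_1,1-p_c)$, gives $\Prob(E(\mathbf y,\sigma))\leq2Me^{-c_1n}$, where $c_1=2c/(9M)$. Taking the geometric mean of the two bounds,
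\begin{equation}\label{mean}
\Prob(E(\mathbf y,\sigma))\leq\sqrt{2M}\,\varepsilon^{k/2}e^{-c_1n/2}.
\end{equation}

Let $s=c_1/(4(6R+1))$ and $Z=\sum_{y\in\Z^d}e^{-s\|y\|}$. The number of sequences $(y_1,\dots,y_k)$ that satisfy \eqref{anchors} is at most $e^{s(6R+1)n}Z^k=e^{c_1n/4}Z^k$. Summing \eqref{mean} over $k$, $\mathbf y$ and $\sigma$, we bound the probability in the statement by
\[
\sqrt{2M}\,e^{-c_1n/4}\sum_{k\geq1}\big(3Z\sqrt\varepsilon\big)^k.
\]
For $\varepsilon\leq\varepsilon_0:=(6Z)^{-2}$, the last sum is at most $1$. \qed

\section{Percolation of finite clusters for \texorpdfstring{$d\geq4$}{d>=4}}\label{perco}

We now assume that $d\geq4$. Fix $\rho\geq0$ and take $R=\rho+3$. Call a vertex $x$ \emph{clear} if $B_\rho(x)$ meets no marked cluster. We first show that clear vertices percolate below $p_c$, and then transfer this to the DaC model above $p_c$ by a coupling.

\begin{Proposition}\label{clear}
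Let $p_1\in(0,p_c)$, and let $\varepsilon_0$ be given by Proposition~\ref{triple}. If $p\in[p_1,p_c)$ and $\varepsilon(p,r,h)\leq\varepsilon_0$, then there is almost surely an infinite nearest-neighbor path of clear vertices.
\end{Proposition}

\paragraph{Proof.}
We sort the vertices into four types, by a construction familiar from dimension theory. For $i=1,2,3$, let $\mathcal M_i(x)$ be the set of marked clusters that meet $B_{\rho+i}(x)$. We say that $x$ is of
\begin{itemize}
\item type 1 if $\mathcal M_1(x)=\mathcal M_2(x)\neq\emptyset$;
\item type 2 if $\mathcal M_2(x)=\mathcal M_3(x)\neq\emptyset$;
\item type 3 if it is a triple point, that is, $|\mathcal M_3(x)|\geq3$;
\item type 4 if $\mathcal M_1(x)=\emptyset$.
\end{itemize}
Every vertex has at least one type. Indeed, if $x$ is not of type 1, 2 or 4, then $\emptyset\subsetneq\mathcal M_1(x)\subsetneq\mathcal M_2(x)\subsetneq\mathcal M_3(x)$.

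Let $L(x)$ be the event that, for some $i\in\{1,2,3\}$, a $*$-path of vertices of type $i$ leads from $x$ to a vertex $x'$ with $\|x'-x\|>\|x\|$. We claim that
\begin{equation}\label{summable}
\sum_{x\in\Z^d}\Prob(L(x))<\infty.
\end{equation}
For $i=3$, erasing loops produces a $*$-path of more than $\|x\|$ distinct triple points, and Proposition~\ref{triple} applies. For $i\in\{1,2\}$, two consecutive vertices $v,v'$ of the path satisfy
\[
\mathcal M_i(v)\subset\mathcal M_{i+1}(v')=\mathcal M_i(v'),
\]
and symmetrically. So $\mathcal M_i$ is constant and nonempty along the path, and some bond cluster meets both $B_R(x)$ and $B_R(x')$. By Theorem~\ref{decay}, the probability of this is exponentially small in $\|x\|$. This proves \eqref{summable}.

By the Borel--Cantelli lemma, there is almost surely an integer $N_0\geq1$ such that $L(x)$ fails whenever $\|x\|\geq N_0$. Fix $n>N_0$. We map the cube $\{-n,\dots,n\}^4$ onto a truncated cone in $\Z^d$ by
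\[
\pi(z)=(\bar z_1,\bar z_2,\bar z_3,\tau,0,\dots,0),\qquad\text{where }\tau=\max(z_4,N_0),\quad\bar z_i=\max(-\tau,\min(z_i,\tau)).
\]
This map is $1$-Lipschitz for the supremum norm, so it sends $*$-paths to $*$-paths. It also satisfies $\|\pi(z)\|=\tau\geq N_0$. Let $W_i$ be the set of $z$ such that $\pi(z)$ is of type $i$. By Theorem~\ref{hex}, some $W_i$ contains a $*$-path between the two faces in direction $i$.

Suppose that $i\leq3$. The image of this path starts at a vertex $x$ whose $i$th coordinate equals $-\|x\|$, and it ends at a vertex whose $i$th coordinate is positive. Then $L(x)$ occurs, contrary to the choice of $N_0$. Hence $i=4$, and there is a $*$-path of vertices of type 4 from a vertex of norm $N_0$ to a vertex of norm $n$.

If $v$ is of type 4, then all of $B_1(v)$ is clear. We can therefore turn this $*$-path into a nearest-neighbor path of clear vertices with the same endpoints. Since $n$ is arbitrary and $B_{N_0}(0)$ is finite, the set of clear vertices has an infinite nearest-neighbor component. \qed

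\paragraph{Proof of Theorem~\ref{main}.}
We treat three ranges of $p$ in turn.

\medskip\noindent\emph{Small $p$.}
Tile $\Z^d$ by cubes of side $2\rho+1$. Choose $p_1\in(0,p_c)$ and $r_1<1$ such that $(r_1(1-p_1)^\Delta)^{(2\rho+1)^d}$ exceeds the site percolation threshold of $\Z^d$. Let $p\leq p_1$ and $r\geq r_1$. By Theorem~\ref{dom}, there is almost surely an infinite path of entirely black cubes, consecutive cubes sharing a face. Joining their centers by straight segments gives the required path, since all bond clusters are finite.

\medskip\noindent\emph{The range $p_1\leq p<p_c$.}
Let $\varepsilon_0$ be given by Proposition~\ref{triple} for this $p_1$, and set $r_0=\max(r_1,1-\varepsilon_0/2)$. For $h=0$, the marked clusters are the white ones, and $\varepsilon(p,r,0)=1-r$. So Proposition~\ref{clear} gives the conclusion for all $r\geq r_0$.

\medskip\noindent\emph{The range $p_c\leq p\leq p_0$.}
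For $u\in(0,1)$, put $h=1-(1-u)^\Delta$. By Theorem~\ref{critical} and dominated convergence, we can fix $u$ so small that
\[
1-\int(1-h)^{|C_0|}\,d\nu_{p_c}\leq\frac{\varepsilon_0}2\qquad\text{and}\qquad\frac{p_c-u^2}{1-u^2}\geq p_1.
\]
Set $p_0=p_c+(1-p_c)u^2/2$. For $p\in[p_c,p_0]$, define $p'$ by $p=p'+(1-p')u^2$. Then $p'\in[p_1,p_c)$. Since cluster sizes are stochastically increasing in the edge parameter, we have $\varepsilon(p',r,h)\leq\varepsilon_0$ for all $r\geq r_0$.

Let $\eta'$ have law $\nu_{p'}$. Split every edge into two halves, one at each endpoint, and activate the halves independently with probability $u$. Declare an edge open in $\eta$ if it is open in $\eta'$ or if both of its halves are active. Then $\eta$ has law $\nu_p$. Declare a vertex a ghost if at least one of the $\Delta$ halves at that vertex is active. The ghosts are independent, have density $h$, and are independent of $\eta'$. Finally, color the clusters of $\eta'$ and those of $\eta$ using the same variables $\kappa$.

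An unmarked cluster of $\eta'$ contains no ghost, so no edge touching it has been added in $\eta$. It is therefore also a cluster of $\eta$, and as such it is finite and black. Proposition~\ref{clear}, applied to $\eta'$, now provides the required path. \qed

\bigskip

Corollary~\ref{cordac} is the case $\rho=0$ of the theorem, together with the fact that $r_c^G(p)=0$ for $p>p_c$. Corollary~\ref{corfin} is the case $r=1$.

\begin{Remark}
It is shown in \cite{GHK} that on $\Z^d$ the threshold $p_{\mathrm{surf}}$ for the existence of an infinite dual surface of plaquettes is at least $\pfin$. Corollary~\ref{corfin} thus also gives $p_{\mathrm{surf}}>p_c$ for all $d\geq4$.
\end{Remark}

Proposition~\ref{triple} holds in every dimension. The assumption $d\geq4$ is used only to give each of the four types its own direction in the Hex theorem. In dimension three, a surface tiled by marked clusters may have a bounded number of isolated triple points per cluster, and this is compatible with Theorem~\ref{three}. Our method therefore leaves the following question unanswered.

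\begin{Question}
On $\Z^3$, is $r_c(p_c)<1$, and is $\pfin>p_c$?
\end{Question}

\end{document}
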